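# The Wulff construction for the random walk penalised by the boundary of its range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We weight an $N$-step simple random walk on $\mathbb Z^d$ by $e^{-\beta|\partial R_N|}$, where $\partial R_N$ is the boundary of its range. For every $d\ge2$ and $\beta>0$ we construct a surface tension and identify the free energy. On the scale $N^{1/(d+1)}$, the range concentrates on the minimisers of a Dirichlet eigenvalue plus an anisotropic perimeter. In the plane it converges in Hausdorff distance to a unique convex shape, which tends to a diamond as $\beta\to\infty$. This proves the shape conjecture of Berestycki and Yadin for $d=2$, and a variational $L^1$ form of it for all $d\ge3$.

## 1. Introduction

Let $(S_k)$ be simple random walk on $\mathbb Z^d$, $d\ge2$, started at $0$, and let $R_N=\{S_0,\dots,S_N\}$. For $A\subset\mathbb Z^d$, let $\partial A$ be the set of sites of $A$ with a neighbour outside $A$. For $\beta>0$ put
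$$
d\mu_N=Z_N^{-1}e^{-\beta|\partial R_N|}\,d\mathbb P,\qquad Z_N=\mathbb E\big[e^{-\beta|\partial R_N|}\big].
$$

### Previous results

When the penalty is the volume $|R_N|$, the free energy was found by Donsker and Varadhan [DV2], and the range is asymptotically a ball. This is due to Bolthausen [Bol] for $d=2$, and to Berestycki–Cerf [BC] and Ding–Fukushima–Sun–Xu [DFSX] for $d\ge3$.

The boundary model was introduced, in continuous time, by Berestycki and Yadin [BY]. They showed that the diameter of the range has order $N^{1/3}$ when $d=2$. For $d\ge3$ they bounded the volume from above and the diameter from below. They conjectured that a limit shape exists and that, in the plane, it becomes a diamond as $\beta\to\infty$.

Biskup and Procaccia [BP1] proved a shape theorem for a planar variant, penalising the outer edge boundary, in the limit $N\to\infty$ followed by $\beta\to\infty$. They doubted that a functional of the form "eigenvalue plus perimeter" would describe their model at finite $\beta$. Berestycki and Cerf call [BY] the initial motivation for their work, and describe its conjecture as "wide open at positive temperature". To my knowledge, neither a limit shape nor the existence of the free energy was known for any finite $\beta$ and $d\ge2$.

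### New results

Write $\bar A=A+[0,1)^d$ and
$$
n=N^{1/(d+1)},\qquad E_N=\frac1n\bar R_N,\qquad \pi_N=\frac1N\sum_{k<N}\delta_{S_k/n}.
$$
For $E\subset\mathbb R^d$ of finite measure let
$$
\lambda(E)=\inf\big\{\|\nabla\varphi\|_2^2:\ \varphi\in H^1(\mathbb R^d),\ \|\varphi\|_2=1,\ \varphi=0\text{ a.e. off }E\big\}.
$$
A minimising $\varphi$ is called a principal eigenfunction of $E$. For a norm $\tau$, let $P_\tau(E)=\int_{\partial^*E}\tau(\nu)\,d\sigma$ be the anisotropic perimeter, where $\nu$ is the outer normal and $\sigma$ is $(d-1)$-dimensional measure. Both quantities may be infinite. Set
$$
\mathcal F(E)=\frac{\lambda(E)}{2d}+P_\tau(E),\qquad \chi=\inf_E\mathcal F(E).
$$
The Faber–Krahn and isoperimetric inequalities give $\chi>0$.

**Theorem 1.** Let $d\ge2$ and $\beta>0$. Formula (3.1) below defines a norm $\tau=\tau_\beta$, invariant under the lattice symmetries, with
$$
\beta|v|_\infty\le\tau(v)\le\beta|v|_\infty+C_d|v|.\tag{1.1}
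$$
For this norm the following hold.

**(a) Free energy.** $\log Z_N=-(\chi+o(1))\,N^{(d-1)/(d+1)}$.

**(b) Shape and local time.** The infimum $\chi$ is attained. For each $\varepsilon>0$ there is $c>0$ such that, for large $N$, with $\mu_N$-probability at least $1-e^{-cn^{d-1}}$ there are a minimiser $E$ of $\mathcal F$ and a principal eigenfunction $\varphi$ of $E$ with
$$
|E_N\triangle E|+d_{\rm Prokhorov}(\pi_N,\varphi^2dx)<\varepsilon .
$$

**(c) Local large deviations.** If $d\ge3$, then for every $E$ of finite measure,
$$
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\,n^{1-d}\log\mu_N(|E_N\triangle E|<\varepsilon)=\chi-\mathcal F(E),
$$
and the same holds with $\liminf$.

**Theorem 2.** Let $d=2$ and $\beta>0$. Up to translations and null sets, $\mathcal F$ has a unique minimiser, a centred convex body $K_\beta$. For each $\varepsilon>0$ there is $c>0$ such that, for large $N$,
$$
\mu_N\Big(\inf_{y\in\mathbb R^2}d_{\rm Hausdorff}\big(N^{-1/3}R_N,\,y+K_\beta\big)>\varepsilon\Big)\le e^{-cN^{1/3}}.
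$$
As $\beta\to\infty$, $\beta^{1/3}K_\beta$ converges to an $\ell^1$-ball.

The statements about the partition function and the range also hold for the continuous-time walk of [BY], with $N$ replaced by $2dt$. For $d\ge3$ I do not prove Hausdorff convergence, nor that the minimiser is unique or convex. The latter are deterministic questions, discussed in [BP2].

### Method

The Donsker–Varadhan profile predicts vanishing local time near the boundary. The walk therefore pays an additional entropy, of the leading order $n^{d-1}$, to build its boundary. We show that this cost is local.

We define $\tau$ as the cost of covering a flat slab with one closed loop. Such loops can be inserted into a longer path, which gives the lower bound (§3). Conversely, the pieces of the walk near a flat interface of size $L$ can be sewn into one loop at negligible cost, provided there are only $o(L^{d-1}/\log L)$ of them (§4). To find a suitable $L$, we prove that both the number of pieces and the failure of flatness are summable over dyadic scales (§5). Since $\sum 1/\log L$ diverges, some scale works (§6).

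The $L^1$ viewpoint comes from the Wulff construction for the Ising model [Bod, CP].

### Conventions

Paths are nearest-neighbour paths. A path $\gamma$ of length $m$ has range $R(\gamma)$ and weight $w(\gamma)=(2d)^{-m}$. The weight of a set of paths is the sum of their weights. We write $B(x,r)$ for a closed Euclidean ball or its set of lattice points, and $\operatorname{bd}$ for topological boundary.

A *square* is a closed $(d-1)$-dimensional cube. A *polyhedron* is the closure of a bounded connected Lipschitz open set whose boundary is a finite union of non-overlapping convex $(d-1)$-polytopes, its faces. For $X\subset\mathbb R^d$ let
$$[X]=\{z\in\mathbb Z^d:(z+[-\tfrac12,\tfrac12]^d)\cap X\ne\emptyset\}.$$
This set is connected if $X$ is.

For $A,Q\subset\mathbb Z^d$, let $H_Q(A)$ be the number of sites of $A\cap Q$ with a neighbour in $Q\setminus A$. If $Q$ is a cube, the relative isoperimetric inequality reads
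$$
\min(|Q\cap A|,|Q\setminus A|)^{1-1/d}\le C\,H_Q(A).\tag{1.2}
$$
Standard facts on sets of finite perimeter are in [M].

## 2. Covering a set by a loop

A *bundle* is a nonempty set of paths with the same initial point, final point and length. We use two operations.

*Insertion.* Suppose every path of a bundle visits $x$. At the first visit to $x$, insert a member of a bundle of loops rooted at $x$. Since the lengths are fixed, this operation is injective. The result is a bundle, and weights multiply.

*Adding sites.* Suppose every path of a bundle visits all of $A\neq\emptyset$, and $A'\supset A$ is finite and connected. By inserting two-step loops we can add the sites of $A'\setminus A$ to the range, at a factor $(2d)^{-2}$ per site.

**Lemma 2.1.** Let $r\ge2$ and $x,y\in\mathbb Z^d$ with $|x-y|\le r$.

(i) There is a bundle from $x$ to $y$ inside $B(x,2r)$, of length at most $Cr^2\log r$ and weight at least $r^{-C}$. We call it a *bridge*.

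(ii) There is a bundle of loops rooted at $x$ that cover $B(x,r)$ and stay in $B(x,9r)$, of length at most $Cr^d\log^3r$ and weight at least $\exp(-Cr^{d-3/2})$.

*Proof.* The Green function of $B(x,2r)$ satisfies $\mathsf G(x,y)\ge cr^{2-d}$ and $\mathsf G(y,y)\le C\log r$; see [LL, Ch. 6]. The probability of staying in this ball for $m$ steps is at most $Ce^{-cm/r^2}$. Stop the walk from $x$ when it leaves the ball or at time $\lceil C'r^2\log r\rceil$, with $C'$ large. It has then hit $y$ with probability at least $cr^{2-d}/\log r$. Choosing the most likely hitting time gives (i).

By a union bound, $q=\lceil Cr^{d-2}\log^2r\rceil$ independent stopped walks cover $B(x,r)$ with probability at least $1/2$. Fix their lengths and endpoints by pigeonhole, losing a factor $r^{-Cq}$. Follow each by a bridge back to $x$, and concatenate. The total weight is at least $\exp(-Cr^{d-2}\log^3r)$, which proves (ii). ∎

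The next lemma says that covering is cheap if the boundary may be blurred.

**Lemma 2.2.** Let $U$ be a polyhedron, $20d\le h\le n$, and $x\in[nU]$. There is a bundle of loops rooted at $x$ that cover $[nU]$ and stay within distance $h$ of $nU$, with length at most $C_Un^d\log^3n$ and weight at least
$$\exp(-C_Uh^{-1/2}n^{d-1}).$$
The constant depends only on the isometry class of $U$.

*Proof.* Let $r(y)=(h+\operatorname{dist}(y,\mathbb R^d\setminus nU))/10$. Put $x_1=x$ and $r_i=r(x_i)$. As long as the balls $B(x_i,r_i/2)$, $i\le j$, do not cover $[nU]$, choose $x_{j+1}\in[nU]$ outside their union and adjacent to it. Then $x_{j+1}\in B(x_i,r_i)$ for some $i\le j$. We can therefore insert successively the bundles of Lemma 2.1(ii) for the pairs $(x_i,r_i)$. They cover $[nU]$ and stay in the $h$-neighbourhood $X$ of $nU$.

Since $r(\cdot)$ is $\frac1{10}$-Lipschitz, the balls $B(x_i,r_i/5)$ are disjoint, and $r(\cdot)$ is comparable to $r_i$ on the $i$-th. For $t\le n$, the $t$-neighbourhood of $\operatorname{bd}(nU)$ has volume at most $C_Utn^{d-1}$. Hence $\sum r_i^d\le C_Un^d$ and
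$$
\sum_i r_i^{d-3/2}\le C\int_X r(y)^{-3/2}dy\le C_Uh^{-1/2}n^{d-1}.\qquad∎
$$

## 3. The surface tension and the lower bound

For a unit vector $\nu$ and $h,L\ge1$ define
$$
\mathcal Z(\nu,h,L)=\sup_{m,\square}\ \mathbb E\Big[e^{-\beta|\partial R_m\cap\{x\cdot\nu\ge0\}|};\ S_m=0,\ R_m\supset\big[\square+[0,h]\nu\big]\Big].
$$
Here $m\in\mathbb N$, and $\square$ ranges over the squares of side $L$ in $\nu^\perp$ centred at $0$. Thus the loop must cover a slab, and it is *charged* only for boundary sites above the base of the slab. Set
$$
\tau_h(\nu)=\liminf_{L\to\infty}\big(-L^{1-d}\log\mathcal Z(\nu,h,L)\big),\qquad \tau(\nu)=\sup_{h\ge1}\tau_h(\nu).\tag{3.1}
$$
Extend $\tau$ by positive homogeneity. It is invariant under the lattice symmetries by definition.

**Proof of (1.1).** Choose a signed coordinate vector $e$ with $e\cdot\nu=|\nu|_\infty$. At least $(|\nu|_\infty-o(1))L^{d-1}$ lattice lines parallel to $e$ meet the slab at a site with $x\cdot\nu\ge0$. Each contains a charged site. This gives the lower bound.

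For the upper bound, apply Lemma 2.2, with blurring distance $20d$, to the cube of side $L$ with top face $\square+h\nu$. Let $X$ be the closed $20d$-neighbourhood of this cube, and add the remaining $O(L^{d-1})$ sites of $[X]$. The resulting bundle has weight at least $e^{-C_dL^{d-1}}$. Every range equals $[X]$, which has $|\nu|_\infty L^{d-1}+O_h(L^{d-2})$ charged sites. ∎

**Lemma 3.1 (tiling).** Let $U$ be a polyhedron, $\mathfrak F$ a set of its faces, and $\kappa>0$. There is $h<\infty$ with the following property. For all large $n$ and every $x\in[nU]$ there is a bundle of loops rooted at $x$, of length $O(n^d\log^3n)$, that cover $[nU]$ and stay within bounded distance of $nU$, such that
$$
\sum_\gamma w(\gamma)e^{-\beta|\partial R(\gamma)\setminus Y|}\ge\exp\Big(-n^{d-1}\Big(\sum_{\Phi\in\mathfrak F}\tau(\nu_\Phi)\sigma(\Phi)+\kappa\Big)\Big).
$$
Here $Y$ is the $h$-neighbourhood of the union of the faces $n\Phi$ with $\Phi\notin\mathfrak F$.

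*Proof.* Let $\delta>0$. Start from the bundle of Lemma 2.2, with $h$ so large that $C_Uh^{-1/2}\le\delta$. For each $\Phi\in\mathfrak F$, with outer normal $\nu$, use $\tau_{4h}\le\tau$ to choose $L\ge h/\delta$, $m$ and $\square$ for which the expectation defining $\mathcal Z(\nu,4h,L)$ is at least $e^{-(\tau(\nu)+\delta)L^{d-1}}$. Call the corresponding bundle of loops a *tile*. It does not depend on $n$.

Pave the hyperplane of $n\Phi$ by translates of $\square$. Keep those whose centre $y$ lies in $n\Phi$, at distance at least $D$ from all other faces, where $D$ is a constant much larger than $m$, $L$ and $h$. For each of them insert a copy of the tile, rooted at a lattice point nearest to $y-2h\nu$.

Consider a boundary site of the final range. If it lies on a tile, it is a boundary site of that tile's range. It is also charged there, because the tile's sites below its root are interior to $[nU]$.

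Otherwise the site is within $h$ of $\operatorname{bd}(nU)$. The slabs of the tiles cover the $h$-neighbourhood of $n\Phi$, except within bounded distance of the other faces and within lateral distance $d$ of the sides of the squares. So the number of such sites outside $Y$ is at most $C_U\delta n^{d-1}+o(n^{d-1})$. Multiply the weights and take $\delta$ small. ∎

**Lemma 3.2.** The function $\tau$ is a norm.

*Proof.* It remains to prove the triangle inequality for linearly independent $v_1,v_2$. We may assume that $\nu=v_1+v_2$ is a unit vector. Let $\square\subset\nu^\perp$ be a centred unit square with one edge direction in the span of $v_1,v_2$, and let $1/\delta$ be an integer.

On top of the plate $\square+[-\delta,\delta]\nu$, place a sawtooth roof of $1/\delta$ triangular prisms whose sloping faces have outer normals $v_i/|v_i|$ and total areas $|v_i|$, $i=1,2$. Apart from these and the bottom, the faces of the resulting polyhedron have total area $O(\delta)$.

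Apply Lemma 3.1 with root $0$ and all faces except the bottom. For any fixed $h'$ and large $n$, the loops cover $[n\square+[0,h']\nu]$, and $Y\subset\{x\cdot\nu<0\}$. Hence $\tau_{h'}(\nu)\le\tau(v_1)+\tau(v_2)+O(\delta)+\kappa$. Let $\delta,\kappa\to0$ and take the supremum over $h'$. ∎

**Lemma 3.3.** If $\mathcal F(E)<\infty$, there are finite disjoint unions $U_k$ of polyhedra with
$$|U_k\triangle E|\to0,\qquad \limsup P_\tau(U_k)\le P_\tau(E),\qquad \limsup\lambda(U_k)\le\lambda(E).$$

*Proof.* Let $\varphi$ be admissible for $\lambda(E)$. Let $f_r$ and $\varphi_r$ be standard mollifications of $1_E$ and $\varphi$ at radius $r$. Fix a small $\delta>0$ and a smooth $\vartheta$ equal to $0$ on $[0,1-2\delta]$ and to $1$ on $[1-\delta,1]$.

If $x$ lies in $X_r=\{1-2\delta\le f_r\le1-\delta\}$, then $\varphi$ vanishes on a fraction at least $c\delta$ of $B(x,r)$. Poincaré's inequality and $|\nabla f_r|\le C/r$ give
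$$
|\varphi_r\nabla(\vartheta\circ f_r)|^2(x)\le C_\delta\,1_{X_r}(x)\,r^{-d}\int_{B(x,r)}|\nabla\varphi|^2 .
$$
The averages on the right converge in $L^1$ and $|X_r|\to0$, so the right side tends to $0$ in $L^1$. Also $\vartheta(f_r)\to1_E$ a.e., and $\nabla\varphi=0$ a.e. off $E$. Therefore $\vartheta(f_r)\varphi_r\to\varphi$ in $H^1$.

By Jensen's inequality, $\int\tau(\nabla f_r)\le P_\tau(E)$. Moreover $f_r$ vanishes at infinity. Let $\tilde f$ be its piecewise affine interpolation on a sufficiently fine regular triangulation. By the coarea formula there is $t\in(\delta,1-3\delta)$, not a value at a vertex, such that $U=\{\tilde f\ge t\}$ satisfies
$$P_\tau(U)\le\frac{P_\tau(E)+\delta}{1-4\delta}.$$
This set is a finite disjoint union of polyhedra, it contains the support of $\vartheta(f_r)\varphi_r$, and $|U\triangle E|\le2\delta^{-1}\|f_r-1_E\|_1$. Let $r\to0$, then $\delta\to0$, and optimise over $\varphi$. ∎

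**Proposition 3.4.** We have $\liminf n^{1-d}\log Z_N\ge-\chi$. If $d\ge3$, then for all $E$ and $\varepsilon>0$,
$$
\liminf n^{1-d}\log\mathbb E\big[e^{-\beta|\partial R_N|};\ |E_N\triangle E|<\varepsilon\big]\ge-\mathcal F(E).
$$

*Proof.* Let $U$ be a polyhedron. Testing with smooth functions supported in its interior shows that the transition matrix restricted to $[nU]$ has top eigenvalue at least $1-(\lambda(U)+o(1))/(2dn^2)$. Since $N/n^2=n^{d-1}$, some $x\in[nU]$ satisfies
$$
\mathbb P_x(R_N\subset[nU])\ge\exp\big(-(\lambda(U)/(2d)+o(1))n^{d-1}\big).
$$
Starting from $x$, first follow a loop from Lemma 3.1 with all faces tiled. This takes $o(N)$ steps. Then stay in $[nU]$ until time $N$, which does not change the range. By translation invariance, $\liminf n^{1-d}\log Z_N\ge-\mathcal F(U)$.

In a disjoint union of polyhedra, keeping only the component with the least eigenvalue does not increase $\mathcal F$. So Lemma 3.3 gives the first claim.

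For the second, approximate $E$ by a disjoint union of polyhedra $U^j$ as in Lemma 3.3. Start with a fixed path of length $O(n)$ that visits each $[nU^j]$ and ends at the point $x$ of the component with least eigenvalue. Insert a loop from Lemma 3.1 for each component, and continue as before. The initial path costs a factor $e^{-O(n)}$, and $n=o(n^{d-1})$. ∎

## 4. Sewing a flat interface into one loop

Let $L$ be a power of $2$, $Q=\{0,\dots,L-1\}^d$ and $Q_0=(0,1)^d$. An *$(\varepsilon,L)$-configuration* is a list $\Gamma=(\gamma_1,\dots,\gamma_k)$ of paths, called *pieces*, such that:

- $k\le\varepsilon L^{d-1}/\log L$;
- each piece starts within distance $\varepsilon L$ of $Q$, has diameter at most $\varepsilon L$, and has length at most $L^2$;
- if $\gamma_i$ ends at a site of $Q$, then $i<k$ and $\gamma_{i+1}$ starts there;
- if $\gamma_i$ starts at a site of $Q$, then $i>1$ and $\gamma_{i-1}$ ends there.

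With $R=\bigcup_iR(\gamma_i)$, put
$$w(\Gamma)=\prod_i w(\gamma_i),\qquad H(\Gamma)=H_Q(R),\qquad G(\Gamma)=Q_0\cap L^{-1}\bar R.$$

**Proposition 4.1.** Let $\mathbb H$ be a half-space with outer normal $\nu$, and let $\sigma_0=\sigma(Q_0\cap\operatorname{bd}\mathbb H)$. For each $\kappa>0$ there is $\varepsilon>0$ such that, for large $L$,
$$
\sum_\Gamma w(\Gamma)e^{-\beta H(\Gamma)}\le\exp\big(-(\tau(\nu)\sigma_0-\kappa)L^{d-1}\big).
$$
The sum is over $(\varepsilon,L)$-configurations with $|G(\Gamma)\triangle(\mathbb H\cap Q_0)|\le\varepsilon$.

*Proof.* **Step 1: reduction.** The *skeleton* of $\Gamma$ consists of $k$ and the endpoints and lengths of the pieces. There are at most $e^{C\varepsilon L^{d-1}}$ skeletons, and the configurations with a given skeleton have total weight at most $1$. We may therefore fix the skeleton, and assume that $\sigma_0>0$ and $H(\Gamma)\le ML^{d-1}$, where $M=(\tau(\nu)\sigma_0+1)/\beta$.

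Choose $h$ and finitely many disjoint squares $\square_j\subset Q_0\cap\operatorname{bd}\mathbb H$, of sides $\ell_j$, with
$$
\tau_h(\nu)\sum_j\ell_j^{d-1}\ge\tau(\nu)\sigma_0-\kappa/2.\tag{4.1}
$$
We take $\delta$ small, then $\varepsilon$ small depending on $\delta$, then $L$ large. Constants $C$ do not depend on these three parameters.

For each $j$ we shall attach to $\Gamma$ a *label*, taking at most $e^{C\delta L^{d-1}}$ values. The label determines a lattice set $F_j\subset Q$ within distance $C\delta L$ of $L\square_j$, and the set $I_j$ of indices of the pieces meeting $F_j$. We shall prove that, for each label,
$$
\sum_{(\gamma_i)_{i\in I_j}}e^{-\beta H_{F_j}(R)}\prod_{i\in I_j}w(\gamma_i)\le e^{C\delta L^{d-1}}\mathcal Z(\nu,h,\ell_jL-2d).\tag{4.2}
$$
The sum is over the sublists that occur in configurations with this label. Such a sublist determines $H_{F_j}(R)$.

This suffices. The $F_j$ are more than $\varepsilon L$ apart, so the $I_j$ are disjoint and $H(\Gamma)\ge\sum_jH_{F_j}(R)$. The remaining pieces have total weight at most $1$. Multiplying the bounds (4.2), summing over labels and skeletons, and using (4.1) proves the proposition. From now on we omit $j$.

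**Step 2: the label.** The *height* of a point is its signed distance from $L\operatorname{bd}\mathbb H$, positive in direction $\nu$. For distinct powers $s$ of $2$, the intervals $[7ds,13ds]$ are disjoint. Among the $\lceil M/\delta\rceil$ largest such powers below $\delta L$, choose one for which at most $\delta L^{d-1}$ of the sites counted by $H(\Gamma)$ have height in this interval. Put $b=ds$, so that $b\ge c_\delta L$.

Let $F$ be the set of lattice points in the box $L\square+[-10b,10b]\nu$. Let $\Sigma$ be the union of the top and lateral faces of this box. We cover the part of $R$ near $\Sigma$ by cubes of small total surface. Partition $\mathbb Z^d$ into dyadic blocks of side $s$, and select the following cubes.

- Select every block with a site within $2b$ of a lateral face. There are at most $C(L/s)^{d-2}$ of these.
- Consider any other block with a site within $2b$ of the top face. Its heights lie in $[7b,13b]$, so $R$ has density less than $2^{-d-1}$ in it when $\varepsilon$ is small. Select its maximal dyadic subcubes in which $R$ has density at least $2^{-d-1}$.

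The cubes of the second kind cover $R$ in their block. By maximality, $R$ has density less than $1/2$ in each of them. So each such cube $D$ has side $r_D\ge2$, and $r_D^{d-1}\le CH_D(R)$ by (1.2). Altogether the selected cubes are disjoint, cover all sites of $R$ within $2b$ of $\Sigma$, and satisfy
$$
\sum_D r_D^{d-1}\le C\delta L^{d-1}.\tag{4.3}
$$

Discard the connected components of their union that have diameter less than $b/2$, and call the remaining family $\mathcal C$. Every site of $R\cap Q$ is joined to $Q^c$ within $R$, as one sees by following successive pieces. Therefore
$$
\mathcal C\text{ covers all sites of }R\text{ within distance }b\text{ of }\Sigma.\tag{4.4}
$$

Let $T=\bigcup_{D\in\mathcal C}\partial D$. The boundary of a cube is connected, and adjacent cubes have adjacent boundaries. Thus $|T|\le C\delta L^{d-1}$, and $T$ has at most $C\delta L^{d-1}/b\le C_\delta L^{d-2}$ components. There are at most $C^m$ connected sets of size $m$ through a given site, so there are at most $e^{C\delta L^{d-1}}$ possibilities for $T$. Given $T$, the family $\mathcal C$ is determined by its lower corners, a subset of $T$, and by its side lengths, whose sum is at most $|T|$. The same bound therefore holds for $\mathcal C$.

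Let $\square'$ be the square of side $\ell L-2d$ that is parallel to $\square$ and centred at $0$. The set $F$ contains at least $cb/h$ disjoint slabs
$$\Pi=z+\big[\square'+[0,h]\nu\big],$$
where $z\in\mathbb Z^d$ is within $\sqrt d/2$ of the axis of the box and has height in $[-2b,-b]$. Choose one with $|\Pi\setminus R|\le C_\delta\,\varepsilon L^{d-1}$. For small $\varepsilon$, the set $\Pi\setminus R$ has at most $\delta L^{d-1}$ elements and at most $e^{\delta L^{d-1}}$ possible values.

The label is $(s,\mathcal C,z,\Pi\setminus R,I)$. There are at most $2^k$ choices of $I$, so the number of labels is as claimed.

**Step 3: sewing.** Fix a label. If a piece has an endpoint in $F$, the piece adjoining it there also meets $F$. Joining pieces at these points turns $(\gamma_i)_{i\in I}$ into at most $k$ *strands*. Their endpoints lie outside $F$ but within $\varepsilon L<b$ of it. Their endpoints and lengths depend only on the skeleton and the label.

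Call a site of $Q$ *low* if its height is at most $-9b$, and fix a low site $o$. By (4.4), each endpoint of a strand is low or lies in a cube of $\mathcal C$. Introduce the following *links*, each of which is a bundle:

1. the lattice edges inside $T$;
2. for each component of $T$, one path of length at most $Cb$ from it to a low site;
3. for each strand endpoint in a cube $D\in\mathcal C$, a bridge to the lower corner of $D$, with $r=\sqrt d\,r_D$ in Lemma 2.1;
4. for each low strand endpoint, and for the low end of each link of type 2, a chain of at most $C_\delta$ bridges with $r=b$, following the segment to $o$.

Links of type 4 stay at heights below $-2b$. Links of types 1 and 2 have total length at most $C\delta L^{d-1}$. There are at most $4k+C_\delta L^{d-2}$ links of types 3 and 4, each of weight at least $L^{-C_\delta}$. Since $k\log L\le\varepsilon L^{d-1}$, the product of the weights of all links is at least $e^{-C\delta L^{d-1}}$.

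Regard the links as edges of a multigraph. It is connected, and its vertices include $T$ and all strand endpoints. Take a spanning tree, and add the strands as further edges. Working from the leaves to the root, give each tree edge multiplicity $1$ or $2$ so that all degrees are even. The parity at the root is automatic, since the sum of the degrees is even.

Fix an Euler circuit. Replace each edge by its strand, or by any member of its link, reversed if necessary. Reversal preserves weights. All lengths are fixed, so the resulting loop determines the original pieces and every choice made.

For each $D\in\mathcal C$, insert at its lower corner a bundle from Lemma 2.2 covering the cube of half-side $20dr_D$ centred there, with blurring distance $20d$. This bundle has weight at least $e^{-Cr_D^{d-1}}$. Each of its ranges has at most $Cr_D^{d-1}$ boundary sites, and contains $D$ and the type 3 links attached to $D$.

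Finally, add the sites of $\Pi\setminus R$ and re-root the loop at its first visit to $z$. The loop has length at most $L^C$, so re-rooting is at most $L^C$-to-one. We obtain a bundle of loops that are rooted at $z$ and cover $\Pi$. By (4.3), the total loss of weight is at most a factor $e^{C\delta L^{d-1}}$.

**Step 4: the charged sites.** Let $R'$ be the range of one of these loops. Then $R'\supset R\cap F$. Let $x\in\partial R'$ have height at least that of $z$, and so at least $-2b$.

If $x$ lies on an inserted covering loop, it is a boundary site of that loop's range. There are at most $C\delta L^{d-1}$ such sites. The same bound holds for the sites on links of type 2 and those in $\Pi\setminus R$.

In the remaining case $x$ lies on a strand, and by (4.4) it is at distance more than $b$ from $\Sigma$. It is within $\varepsilon L$ of $F$ and far from the bottom face. So $x$ and all its neighbours lie in $F$, and $x$ is counted by $H_F(R)$.

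The loop therefore has at most $H_F(R)+C\delta L^{d-1}$ charged sites. Translating by $-z$ and using the definition of $\mathcal Z$ gives (4.2). ∎

## 5. Two estimates that are summable over scales

### Flatness

We measure the failure of monotonicity along lines, an idea used by Cheeger, Kleiner and Naor [CKN]. For $G\subset Q_0$ let
$$
\alpha(G)=\int_{Q_0}\int_{Q_0}\int_0^1 1\big\{1_G(x)=1_G(y)\ne1_G(x+s(y-x))\big\}\,ds\,dx\,dy .
$$
This is continuous in $L^1$, since each of the three points has a bounded density.

**Lemma 5.1.** (i) If $\alpha(G)=0$, then $G=Q_0\cap\mathbb H$ a.e. for some half-space $\mathbb H$.

(ii) Let $A\subset\mathbb Z^d$ be finite. For each power $L$ of $2$, let $\mathcal Q_L$ be a family of disjoint lattice cubes of side $L$. Let $G_Q$ be $\bar A\cap\bar Q$, translated and rescaled to $Q_0$. Then
$$
\sum_L\sum_{Q\in\mathcal Q_L}L^{d-1}\alpha(G_Q)\le C|\partial A|.
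$$

*Proof.* (i) Let $x,y$ be density points of $G$, and $z=x+s(y-x)$ with $0<s<1$. Choose $x',y',s'$ uniformly in $B(x,r)$, $B(y,r)$ and $[s,s+r^2]$. As $r\to0$, the points $x'$ and $y'$, and hence $z'=x'+s'(y'-x')$, lie in $G$ with probability tending to $1$. The density of $z'$ is at least $cr^{-d}$ on $B(z,r/4)$, so $z$ is a density point.

Thus the density points of $G$ form a convex set. So do those of $Q_0\setminus G$. Separate the two sets by a hyperplane.

(ii) A pair $x,y$ lies in at most one cube of each scale, and only when $L\ge|x-y|/\sqrt d$. With $f=1_{\bar A}$, the sum is therefore at most
$$
C\iint\int_0^1\frac{1\{f(x)=f(y)\ne f(x+s(y-x))\}}{|x-y|^{d+1}}\,ds\,dx\,dy .
$$
Use polar coordinates for $y-x$. The integral becomes an integral, over directions $e$ and over lines parallel to $e$, of
$$
\iiint_{u<t<v}\frac{1\{f(u)=f(v)\ne f(t)\}}{(v-u)^3}\,du\,dt\,dv .
$$
When the numerator is nonzero, $t$ lies in a bounded maximal interval on which $f$ is constant, and $u,v$ lie on opposite sides of this interval. An interval of length $l$ contributes at most
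$$l\int_{u<0}\int_{v>l}(v-u)^{-3}\,dv\,du=\tfrac12.$$
So each line contributes at most its number of crossings of $\operatorname{bd}\bar A$. For each $e$, these numbers integrate to at most $\sigma(\operatorname{bd}\bar A)\le2d|\partial A|$. ∎

**Corollary 5.2.** Let $\psi\in C_c^\infty(Q_0)$ with $0\le\psi\le1$, and put $v(G)=\int_G\nabla\psi$. For all $\eta,\kappa>0$ there is $\varepsilon>0$ such that, for large $L$,
$$
\sum_\Gamma w(\Gamma)\exp\big(L^{d-1}\tau(v(G(\Gamma)))-\beta H(\Gamma)\big)\le e^{\kappa L^{d-1}}.
$$
The sum is over $(\varepsilon,L)$-configurations with $H(\Gamma)\le L^{d-1}/\eta$ and $\alpha(G(\Gamma))\le\varepsilon$.

*Proof.* For a half-space, $v(Q_0\cap\mathbb H)=\nu\int_{\operatorname{bd}\mathbb H}\psi\,d\sigma$, so $\tau(v)\le\tau(\nu)\sigma_0$. By Proposition 4.1 and the continuity of $v$, the part of the sum with $G(\Gamma)$ in a small $L^1$-neighbourhood of $Q_0\cap\mathbb H$ is at most $e^{\kappa L^{d-1}/2}$, for small $\varepsilon$.

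The sets $Q_0\cap\mathbb H$ form a compact family, so finitely many such neighbourhoods cover it. The sets $G(\Gamma)$ have bounded perimeter. By BV compactness and Lemma 5.1(i), they lie in the union of these neighbourhoods when $\varepsilon$ is small. ∎

### The number of pieces

From now on, a *scale* is a power $L$ of $2$ with $\log^2n\le L\le\sqrt n$. Then
$$
\sum_{L}\frac1{\log L}\longrightarrow\infty\qquad(n\to\infty).\tag{5.1}
$$
Fix $0<\varepsilon\le1/2$ and $\theta>0$. Cut the infinite walk into successive *$L$-pieces*: a piece ends as soon as its displacement reaches $\varepsilon L/4$ or its length reaches $L^2$. For large $n$, each piece has diameter at most $\varepsilon L$.

For finite $A\subset\mathbb Z^d$ define
$$
\rho_A(x)=\inf\{r\in\mathbb N,\ r\ge1:\ |B(x,r)\setminus A|\ge\theta r^d\}.
$$
Call an $L$-piece *exposed* if its initial point $x$ satisfies $|B(x,dL)\setminus A|\ge\theta(2dL)^d$. Then $\rho_A\le2dL$ all along the piece. Let $K_L(A)$ be the number of exposed $L$-pieces completed by time $N$.

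Finally, let $\hat R$ be $R_N$ together with the finite components of its complement that have fewer than $\log n$ boundary edges.

**Lemma 5.3.** Given $a,M,\varepsilon,\theta$, there is $C$ such that the following holds for large $N$, outside an event of $\mathbb P$-probability at most $e^{-an^{d-1}}$. If $|\partial R_N|\le Mn^{d-1}$, then
$$
|\hat R\setminus R_N|\le Cn^{d-1}\log n,\qquad
\sum_{k<N}\rho_{\hat R}(S_k)^{-2}\le Cn^{d-1},\qquad
\sum_LK_L(\hat R)\le Cn^{d-1}.
$$

*Proof.* A finite set with $m$ boundary edges has at most $m^2$ sites. This gives the first bound.

Since $R_N$ is connected, each component of $R_N^c$ has connected complement. Its edge boundary is therefore connected, where two edges are adjacent if they lie in a common unit plaquette [T]. There are at most $n^CC^m\le e^{C'm}$ such edge sets of size $m\ge\log n$ within distance $N+1$ of the origin. Hence, on $\{|\partial R_N|\le Mn^{d-1}\}$, the set $\hat R$ takes at most $e^{Cn^{d-1}}$ values. We fix one value $A$, write $\rho=\rho_A$, and finish with a union bound.

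*A Hardy inequality.* We use a maximal function argument, as in [H]. Let $\varphi$ vanish off $A$, and let $r=\rho(x)<\infty$. Join $x$ to each $y\in B(x,r)\setminus A$ by a self-avoiding lattice path within bounded distance of the segment $[x,y]$. A site $z$ lies on at most $Cr^d(1+|z-x|)^{1-d}$ of these paths. Averaging over $y$ gives
$$
|\varphi(x)|\le\frac C\theta\sum_{z\in B(x,Cr)}\frac{|\nabla\varphi|(z)}{(1+|z-x|)^{d-1}}\le C\rho(x)\,\mathcal M|\nabla\varphi|(x).
$$
Here $|\nabla\varphi|(z)=\max_{z'\sim z}|\varphi(z')-\varphi(z)|$, and $\mathcal M$ is the Hardy–Littlewood maximal operator, which is bounded on $\ell^2(\mathbb Z^d)$. So, with $V=c\rho^{-2}$ and $\mathsf P$ the transition operator,
$$
\langle\varphi,\mathsf P\varphi\rangle\le\langle\varphi,(1-V)\varphi\rangle\le\langle\varphi,e^{-V}\varphi\rangle .
$$
The matrix $e^{V/2}\mathsf Pe^{V/2}$ restricted to $A$ is symmetric with nonnegative entries, so its norm is at most $1$. Consequently
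$$
\mathbb P\Big(R_N\subset A,\ \sum_{k<N}\rho(S_k)^{-2}\ge t\Big)\le C|A|^{1/2}e^{-ct}.\tag{5.2}
$$

*Counting all scales at once.* Put $X_{k+1}=S_{k+1}-S_k$. A completed $L$-piece with time interval $[s,s']$ satisfies
$$
1\le\frac{16|S_{s'}-S_s|^2}{\varepsilon^2L^2}+\frac{s'-s}{L^2},
\qquad
|S_{s'}-S_s|^2=\sum_{k=s}^{s'-1}\big(2(S_k-S_s)\cdot X_{k+1}+1\big).
$$
Sum this over the exposed pieces of all scales. For an exposed piece unfinished at time $N$, add the nonnegative right side with $s'=N$. At time $k$, only scales $L\ge\rho(S_k)/(2d)$ contribute. Summing geometric series, we obtain
$$
\sum_LK_L(A)\le\sum_{k<N}b_k\cdot X_{k+1}+C\sum_{k<N}\rho(S_k)^{-2},
$$
where $b_k$ depends only on $S_0,\dots,S_k$ and $|b_k|\le C/\rho(S_k)$.

The process $\exp\sum_{k<m}(b_k\cdot X_{k+1}-|b_k|^2/2)$ is a supermartingale. So, with probability at least $1-e^{-t}$,
$$
\sum_LK_L(A)\le t+C\sum_{k<N}\rho(S_k)^{-2}.
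$$
Combine this with (5.2), taking $t$ to be a large multiple of $n^{d-1}$, and sum over $A$. ∎

## 6. The upper bound

Let $W=\{p:\ p\cdot v\le\tau(v)\text{ for all }v\}$. A *test pair* $(g,\xi)$ consists of $g\in C_c^\infty(\mathbb R^d)$ and $\xi\in C_c^\infty(\mathbb R^d;W)$. Put
$$
\mathcal D(g,\pi)=-\frac1{2d}\int(\Delta g+|\nabla g|^2)\,d\pi,
$$
$$
J_N(g,\xi)=\mathcal D(g,\pi_N)+\int_{E_N}\operatorname{div}\xi+\beta n^{1-d}H_{\rm out}.
$$
Here $H_{\rm out}$ is the number of sites of $\partial R_N$ at distance more than $d\sqrt n$ from $n\operatorname{supp}\xi$.

**Proposition 6.1.** Fix $a,\Lambda>0$. Uniformly over test pairs with $\|g\|_{C^3}+\|\xi\|_{C^1}\le\Lambda$,
$$
\mathbb E\big[e^{-\beta|\partial R_N|};\ J_N(g,\xi)\ge a\big]\le\exp\big(-(a-o(1))n^{d-1}\big).
$$

*Proof.* We may assume $|\partial R_N|\le Mn^{d-1}$, with $M=a/\beta$. Fix a small $\kappa>0$, and a function $\psi$ as in Corollary 5.2 with $\int\psi\ge1-\kappa$. For a lattice cube $Q$, write $H_Q=H_Q(R_N)$. Let $G_Q\subset Q_0$ be the rescaled trace of $\bar R_N$ on $\bar Q$, and let $\psi_Q$ be $\psi$ transported to $\bar Q$.

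**Step 1: grids.** At scale $L$, consider cubes of side $L$ arranged periodically with period $L+\lceil\kappa L\rceil$. By averaging over integer translations, we can choose such a grid $\mathcal Q_L$, depending on the path, with
$$
\int_{\operatorname{bd}\bar R_N}\Big(1-\sum_{Q\in\mathcal Q_L}\psi_Q\Big)d\sigma\le C\kappa n^{d-1}.
$$
The field $\xi(\cdot/n)$ takes values in $W$ and varies by $O(L/n)$ on a cube. The divergence theorem gives
$$
n^{d-1}\int_{E_N}\operatorname{div}\xi\le\sum_{Q\in\mathcal Q_L:\ \bar Q\cap n\operatorname{supp}\xi\ne\emptyset}L^{d-1}\tau(v(G_Q))+C\kappa n^{d-1}.\tag{6.1}
$$

Call $Q$ *mixed* if $\eta\le|G_Q|\le1-\eta$ and $H_Q\le L^{d-1}/\eta$. We have $|v(G)|\le C_\psi\min(|G|,1-|G|)$. By (1.2), a cube that is not mixed therefore satisfies
$$L^{d-1}\tau(v(G_Q))\le C_\psi\eta^{1/d}H_Q.$$
Choose $\eta$ so that these cubes contribute at most $\kappa n^{d-1}$ to (6.1). Again by (1.2), there are at most $C_\eta(n/L)^{d-1}$ mixed cubes. Choose $\varepsilon<\kappa/3$ from Corollary 5.2, applied with $\kappa/C_\eta$ in place of $\kappa$.

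**Step 2: a good scale.** Take $\theta=\eta(2d)^{-d}/2$, and discard the exceptional event of Lemma 5.3. By Lemmas 5.1 and 5.3 and by (5.1), some scale $L$ satisfies
$$
K_L(\hat R)+L^{d-1}\sum_{Q\in\mathcal Q_L}\alpha(G_Q)\le o(1)\,\frac{n^{d-1}}{\log L}.\tag{6.2}
$$
The $o(1)$ is uniform in the path. Let $\Gamma_Q$ be the chronological list of the $L$-pieces that start before time $N$ within distance $\varepsilon L$ of $Q$. Call a mixed cube *good* if:

1. $\alpha(G_Q)\le\varepsilon$;
2. it is at distance more than $2L$ from $S_0$ and $S_N$;
3. it contains at most $\eta L^d/2$ sites of $\hat R\setminus R_N$;
4. $\Gamma_Q$ has at most $\varepsilon L^{d-1}/\log L$ pieces.

Only $o((n/L)^{d-1})$ mixed cubes are not good. For condition 1 this follows from (6.2), and for condition 2 it is clear. Condition 3 fails for at most $Cn^{d-1}L^{-d}\log n$ cubes, and $L\ge\log^2n$. If conditions 2 and 3 hold, every piece of $\Gamma_Q$ is completed by time $N$ and is exposed. Different cubes have disjoint lists, so (6.2) handles condition 4.

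Thus (6.1) remains true, with a larger $C$, when the sum is restricted to the family $\mathcal G$ of good cubes meeting $n\operatorname{supp}\xi$. For $Q\in\mathcal G$, the list $\Gamma_Q$ contains every piece that meets $Q$ before time $N$. It is a translate of a configuration counted in Corollary 5.2. The number of possible pairs $(L,\mathcal G)$ is at most
$$\sum_L\exp\big(C(n/L)^{d-1}\log n\big)=e^{o(n^{d-1})}.$$

**Step 3: change of measure.** Following Donsker and Varadhan, let $\mathbb P^g$ be the chain with transition probabilities
$$\frac1{2d}\exp\big(g(y/n)-g(x/n)-u(x)\big),\qquad y\sim x,$$
where $u(x)$ is the normalising constant. Taylor's formula gives
$$u(x)=\frac{(\Delta g+|\nabla g|^2)(x/n)}{2dn^2}+O(n^{-3}).$$
Hence, on $N$-step paths,
$$
\frac{d\mathbb P}{d\mathbb P^g}=\exp\big(-n^{d-1}\mathcal D(g,\pi_N)+O(n^{d-2})\big).
$$
Also, for large $n$, the $\mathbb P^g$-probability of following a given piece $\gamma$ from its initial point is at most $2w(\gamma)$.

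Since $|\partial R_N|\ge H_{\rm out}+\sum_{\mathcal G}H_Q$, on $\{J_N\ge a\}$ we obtain
$$
e^{-\beta|\partial R_N|}\frac{d\mathbb P}{d\mathbb P^g}\le e^{-(a-C\kappa)n^{d-1}}\prod_{Q\in\mathcal G}\exp\big(L^{d-1}\tau(v(G_Q))-\beta H_Q\big).\tag{6.3}
$$

Now fix $L$, $\mathcal G$ and prescribed lists $(\Gamma_Q)_{Q\in\mathcal G}$, with $k_Q$ pieces in $\Gamma_Q$. Consider the event that, for each $Q$, the first $k_Q$ pieces starting within $\varepsilon L$ of $Q$ are the prescribed ones. When a piece starts, the past determines whether it is prescribed and, if so, which path it must follow. Successive conditioning bounds the $\mathbb P^g$-probability of this event by $\prod_Q2^{k_Q}w(\Gamma_Q)$.

We have $\sum k_Q=o(n^{d-1})$. Summing (6.3) over the lists by Corollary 5.2, and then over $(L,\mathcal G)$, gives $\exp(-(a-C\kappa-o(1))n^{d-1})$. Here $C$ does not depend on $\kappa$, which is arbitrary. ∎

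## 7. Proofs of the theorems

We use two standard duality formulas. The first is
$$P_\tau(E)=\sup_\xi\int_E\operatorname{div}\xi,$$
where $\xi\in C_c^\infty(\mathbb R^d;W)$ may be required to have support in any given neighbourhood of the closure of $E$. The second is the Donsker–Varadhan formula [DV1, MV]. For a finite measure $\pi$, the supremum $\sup_g\mathcal D(g,\pi)$ equals $\frac1{2d}\|\nabla\varphi\|_2^2$ if $\pi=\varphi^2dx$ with $\varphi\in H^1$, and is infinite otherwise.

The lack of compactness is handled by a decomposition into profiles, as in Lions' concentration-compactness method and in [MV].

**Lemma 7.1.** Let $a\ge0$, and let $\mathcal A_N$ be events with
$$\limsup n^{1-d}\log\mathbb E\big[e^{-\beta|\partial R_N|};\mathcal A_N\big]\ge-a.$$
Along a subsequence there are paths in $\mathcal A_N$, and at most countably many mutually diverging sequences $y_N^i\in\mathbb Z^d$, such that
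$$
E_N-y_N^i\to E^i\ \text{ in }L^1_{\rm loc},\qquad \pi_N(\cdot+y^i_N)\to\pi^i=\varphi_i^2dx\ \text{ vaguely}.
$$
Each $\varphi_i\in H^1$ vanishes off $E^i$, and
$$
\sum_i\|\varphi_i\|_2^2=1,\qquad \sum_i\Big(\frac{\|\nabla\varphi_i\|_2^2}{2d}+P_\tau(E^i)\Big)\le a.\tag{7.1}
$$
Moreover, for finitely many test pairs $(g_i,\xi_i)$ and any neighbourhoods $O_i$ of $\operatorname{supp}\xi_i$,
$$
\sum_i\Big(\mathcal D(g_i,\pi^i)+\int_{E^i}\operatorname{div}\xi_i\Big)+\beta\limsup n^{1-d}\Big|\partial R_N\setminus\bigcup_in(y_N^i+O_i)\Big|\le a.\tag{7.2}
$$

*Proof.* Fix a countable list of test pairs that approximates every test pair in $C^2$, with supports in arbitrarily small neighbourhoods of the original supports. For fixed $k$, consider sums of at most $k$ disjointly supported translates of the first $k$ pairs, by vectors of $\mathbb Z^d\cap[-N,N]^d$. There are polynomially many such sums, and their norms are bounded uniformly in $N$.

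By Proposition 6.1, the paths for which one of these sums has $J_N\ge a+1/k$ contribute at most $e^{-(a+1/k-o(1))n^{d-1}}$. The paths with $|\partial R_N|>(a+1)n^{d-1}/\beta$ are also negligible. So is the exceptional event of Lemma 5.3, applied with $a+1$ and with $\theta$ equal to one third of the volume of the unit ball. We can therefore choose $N_k\to\infty$ and paths in $\mathcal A_{N_k}$ that avoid these three events.

Along this sequence the sets $E_N$ have bounded perimeter, and hence bounded volume. For fixed $r>0$, the first two bounds of Lemma 5.3 give
$$
\limsup\ \pi_N\big\{x:\ |B(x,r)\cap E_N|\le\tfrac12|B(x,r)|\big\}\le Cr^2.\tag{7.3}
$$
Indeed, if $S_k/n$ lies in this set, then $\rho_{\hat R}(S_k)\le\lceil rn\rceil$ for large $n$.

Order the cubes $z+[0,1)^d$, $z\in\mathbb Z^d\cap[-N,N]^d$, by decreasing volume of their intersection with $E_N$. Call their corners $z_N^1,z_N^2,\dots$. Along a subsequence, each difference $z_N^j-z_N^k$ is eventually constant or tends to infinity. Choose one representative $y_N^i$ from each class of sequences with bounded differences. By compactness, the limits $E^i$ and $\pi^i$ exist along a further subsequence.

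The choice of the paths gives (7.2), first for pairs in the countable list and then for all pairs by approximation. The duality formulas give $\pi^i=\varphi_i^2dx$ and the inequality in (7.1).

For $r\le1$, a point outside the set in (7.3) is within distance $1$ of a unit cube containing a volume at least $cr^d$ of $E_N$. Such a cube is among the first $Cr^{-d}$. Hence $1\ge\sum_i\pi^i(\mathbb R^d)\ge1-Cr^2$, and the total mass is $1$.

Finally, (7.3) implies that the open set $\{x:|B(x,r)\cap E^i|<\frac12|B(x,r)|\}$ has $\pi^i$-mass at most $Cr^2$. By Lebesgue's density theorem and Fatou's lemma, $\varphi_i=0$ a.e. off $E^i$. ∎

**Proof of Theorem 1.** For $m>0$, scaling gives
$$
\frac{m\lambda(E)}{2d}+P_\tau(E)=m^{\frac{d-1}{d+1}}\mathcal F\big(m^{-\frac1{d+1}}E\big)\ge m^{\frac{d-1}{d+1}}\chi .
$$
With $m_i=\|\varphi_i\|_2^2$, (7.1) therefore implies
$$
a\ge\chi\sum_im_i^{(d-1)/(d+1)}\ge\chi.\tag{7.4}
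$$
Taking $\mathcal A_N$ to be the whole space and using Proposition 3.4 proves (a).

Suppose now that Lemma 7.1 applies with $a=\chi$. Equality in (7.4) forces one mass, say $m_1$, to equal $1$. Then $E=E^1$ minimises $\mathcal F$, and $\varphi_1$ is a principal eigenfunction of $E$. In particular, minimisers exist. No mass is lost, so $\pi_N(\cdot+y_N^1)\to\varphi_1^2dx$ weakly.

We claim that $E_N'=E_N-y_N^1$ converges to $E$ in $L^1(\mathbb R^d)$. Let $\delta>0$. Apply (7.2) with one nearly optimal test pair. It gives $r_0$ such that $E_N'$ has perimeter at most $\delta$ outside $B(0,r_0)$, for large $N$. Increase $r_0$ so that $|E\setminus B(0,r_0)|\le\delta$.

By local convergence, some sphere with radius in $[r_0,r_0+1]$ meets $E_N'$ in area at most $2\delta$. The isoperimetric inequality then gives $|E_N'\setminus B(0,r_0+1)|\le C\delta^{d/(d-1)}$. This proves the claim.

If (b) failed, then by (a) the complements of the events in (b) would satisfy the hypothesis of Lemma 7.1 with $a=\chi$. This contradicts the convergence just proved, since translates of minimisers are minimisers.

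The lower bound in (c) follows from Proposition 3.4 and (a). For the upper bound, suppose that
$$\lim_{\varepsilon\to0}\limsup_Nn^{1-d}\log\mathbb E\big[e^{-\beta|\partial R_N|};\ |E_N\triangle E|<\varepsilon\big]=-a>-\infty.$$
Apply Lemma 7.1 to the events $\{|E_N\triangle E|<\varepsilon_N\}$, with $\varepsilon_N\to0$ slowly enough. Then $E_N\to E$ in $L^1$. So at most one of the sets $E^i$ has positive measure, and it is a translate of $E$. It carries all the mass, and (7.1) gives $\mathcal F(E)\le a$. ∎

**Proof of Theorem 2.** We use the following results of Biskup and Procaccia [BP2, §1.1]. For every norm on $\mathbb R^2$, the sum of $\lambda$ and the associated perimeter has a minimiser among Jordan domains. It is convex, centrally symmetric and unique up to translation. The centred minimiser depends continuously on the norm, in Hausdorff distance. For the $\ell^\infty$ norm it is an $\ell^1$-ball.

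Let $K_\beta$ be the closure of the centred minimiser for the norm $4\tau_\beta$. This norm is invariant under a quarter turn, so it does not matter whether it is applied to normals or to tangents.

Let $E$ minimise $\mathcal F$ among all sets, and take $U_k$ from Lemma 3.3. Let $U_k'$ be a component with least eigenvalue. Since $\mathcal F(U_k')\ge\chi$ and $\mathcal F(U_k)\to\chi$, the other components have total perimeter, and hence area, tending to $0$. Thus $U_k'\to E$ in $L^1$.

In the plane, passing from a connected polygon to its convex hull does not increase $P_\tau$. A subsequence of the hulls of the $U_k'$ therefore converges to a convex body $K\supset E$, with $P_\tau(K)\le P_\tau(E)$ and $\lambda(K)\le\lambda(E)$. By minimality both are equalities, and $K$ is a translate of $K_\beta$. A principal eigenfunction of $E$ is then one of $K$, so it does not vanish in the interior of $K$. Hence $E=K$ a.e.

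If the probability bound failed, the proof of Theorem 1(b) would give paths whose rescaled ranges stay $\varepsilon$-far from all translates of $K_\beta$, while $E_N-y_N\to K$ in $L^1$ for one such translate $K$. By (7.2), for every neighbourhood $O$ of $K$,
$$
|\partial R_N\setminus n(y_N+O)|=o(n).\tag{7.5}
$$
The $L^1$ convergence puts $K$ within distance $o(1)$ of $R_N/n-y_N$. So this set must contain a point at distance more than $\varepsilon$ from $K$.

Take a closed half-plane at distance $\varepsilon/2$ from $K$ that contains this point at depth at least $\varepsilon/2$. The range is connected, so its part in the corresponding unscaled half-plane meets at least $c\varepsilon n$ distinct rows, or that many distinct columns. In each such row or column, move in a direction that stays in the half-plane until a site of $\partial R_N$ is reached. This gives $c\varepsilon n$ boundary sites and contradicts (7.5).

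Finally, by scaling, $\beta^{1/3}K_\beta$ is the minimiser for the norm $4\tau_\beta/\beta$. By (1.1), this norm converges to $4|\cdot|_\infty$, uniformly on the unit circle. Hence $\beta^{1/3}K_\beta$ converges to an $\ell^1$-ball. ∎

**Continuous time.** The walk of [BY] makes a Poisson number $N_t$ of jumps by time $t$, with mean $2dt$. Its partition function is $\sum_N\mathbb P(N_t=N)Z_N$, and the law of its range is the corresponding mixture of the laws under $\mu_N$. For $0<\delta<1/(d+1)$,
$$\mathbb P(|N_t-2dt|>t^{1-\delta})\le2e^{-ct^{1-2\delta}},$$
which is negligible at the exponential scale $t^{(d-1)/(d+1)}$. The statements about the partition function and the range therefore carry over, with $n=(2dt)^{1/(d+1)}$.

## References

- [BC] N. Berestycki, R. Cerf, The random walk penalised by its range in dimensions $d\ge3$, *Ann. H. Lebesgue* 4 (2021), 1–79.
- [BY] N. Berestycki, A. Yadin, Condensation of a self-attracting random walk, *Ann. Inst. H. Poincaré Probab. Statist.* 55 (2019), 835–861.
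- [BP1] M. Biskup, E. B. Procaccia, Eigenvalue versus perimeter in a shape theorem for self-interacting random walks, *Ann. Appl. Probab.* 28 (2018), 340–377.
- [BP2] M. Biskup, E. B. Procaccia, Shapes of drums with lowest base frequency under non-isotropic perimeter constraints, *Trans. Amer. Math. Soc.* 372 (2019); arXiv:1603.03871.
- [Bod] T. Bodineau, The Wulff construction in three and more dimensions, *Comm. Math. Phys.* 207 (1999).
- [Bol] E. Bolthausen, Localization of a two-dimensional random walk with an attractive path interaction, *Ann. Probab.* 22 (1994).
- [CP] R. Cerf, Á. Pisztora, On the Wulff crystal in the Ising model, *Ann. Probab.* 28 (2000).
- [CKN] J. Cheeger, B. Kleiner, A. Naor, Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$, *Acta Math.* 207 (2011).
- [DFSX] J. Ding, R. Fukushima, R. Sun, C. Xu, Geometry of the random walk range conditioned on survival among Bernoulli obstacles, *Probab. Theory Related Fields* 177 (2020).
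- [DV1] M. D. Donsker, S. R. S. Varadhan, Asymptotic evaluation of certain Markov process expectations for large time, I, *Comm. Pure Appl. Math.* 28 (1975).
- [DV2] M. D. Donsker, S. R. S. Varadhan, On the number of distinct sites visited by a random walk, *Comm. Pure Appl. Math.* 32 (1979).
- [H] P. Hajłasz, Pointwise Hardy inequalities, *Proc. Amer. Math. Soc.* 127 (1999).
- [LL] G. F. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
- [M] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.
- [MV] C. Mukherjee, S. R. S. Varadhan, Brownian occupation measures, compactness and large deviations, *Ann. Probab.* 44 (2016).
- [T] Á. Timár, Boundary-connectivity via graph theory, *Proc. Amer. Math. Soc.* 141 (2013).
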